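\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mm}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\vdim}{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
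\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Symplectic resolutions of fission varieties]{Symplectic resolutions of multiplicative quiver varieties, wild character varieties and other fission varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which multiplicative quiver varieties admit a symplectic resolution, for all quivers, parameters and dimension vectors. The answer holds for all fission varieties of type A. These include Boalch's varieties of coloured quivers and the wild character varieties for $\GL_n$, in any genus and with any ramification. Each such variety is a product of symmetric powers of varieties containing a stable point. A variety of the latter kind has a symplectic resolution exactly when its dimension vector is $q$-indivisible or its dimension is ten. Existence of a projective resolution, of a proper one, and of proper ones \'etale locally are all equivalent. This completes and extends the classification of Schedler and Tirelli.
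\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The multiplicative quiver varieties $\mm_{q,\theta}(Q,\alpha)$ of \cite{CBS,Yam} are moduli spaces of semistable modules over multiplicative preprojective algebras. Schedler and Tirelli asked when they have symplectic resolutions. Their main theorem \cite[Theorem 1.5]{ST} concerns non-empty varieties whose dimension vector lies in a set of roots $\Sigma_{q,\theta}$ and is not of O'Grady's ``$(2,2)$'' type. It gives a resolution if $\alpha$ is $q$-indivisible. It excludes one if $\alpha$ is a proper multiple of the dimension vector of a stable module. They left open the $(2,2)$ case, the other divisible vectors, the multiples of isotropic roots, and the reduction of a general vector to $\Sigma_{q,\theta}$.

Kaplan and Schedler \cite{KS} have since shown that these varieties are formally locally Nakajima quiver varieties, and hence normal with symplectic singularities. For Nakajima varieties, Bellamy and Schedler \cite{BS} decide when a projective resolution exists, and exclude proper ones under an extra divisibility hypothesis. To pass from there to a classification one has to know which local models occur. For star-shaped quivers this is the Deligne--Simpson problem, whose solution was completed by Crawley-Boevey and Hubery \cite{CBH} and by Shu \cite{Shu1}; see also Hennecart \cite{Hen}. Shu has also described isotropic tame character varieties as symmetric powers \cite[Theorem 4.4]{Shu1}, and proved that all tame character varieties are irreducible \cite{Shu2}. Hiroe and Yamakawa \cite{HY} compare unramified wild character varieties with tame ones birationally.

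Here we solve the problem for every quiver, with no projectivity assumption on the resolution. We work with the larger class of Boalch's fission varieties \cite{Bo14} for general linear groups, allowing ramification as in \cite{BY}. All varieties are complex and reduced. Resolutions are proper, but need not be projective.

\subsection{Summary of results on character varieties}
Fix a compact Riemann surface of genus $g$ with finitely many marked points. Let $\cC$ be \emph{formal data} of rank $n$. This means that at each point we are given an irregular class, possibly ramified or zero, and a conjugacy class of formal monodromy. We assume that the determinants of the formal monodromies have product $1$. Let $\cX(g,\overline\cC)$ be the wild character variety in which the formal monodromies lie in the closures of the given classes \cite{Bo14,BY}. Call $\cC$ \emph{$q$-divisible} if it is the direct sum $m\cdot\cC'$ of $m\ge2$ copies of formal data which again satisfy the determinant condition.

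\begin{thm}\label{t:wild}
If $\cX(g,\overline\cC)$ is non-empty, it is an irreducible symplectic singularity. Suppose that some irreducible connection has formal data $\cC$. Then $\cX(g,\overline\cC)$ admits a symplectic resolution if and only if $\cC$ is $q$-indivisible or $\dim\cX(g,\overline\cC)=10$. In that case it admits a projective one.
\end{thm}

Varieties with no such irreducible connection are covered by Theorem \ref{t:main} below. In the tame case, $\cC=(\cC_1,\dots,\cC_k)$ is a tuple of conjugacy classes. Put
\[
2p(\cC)=2+(2g-2)n^2+\sum_i\dim\cC_i,\qquad
\ell=\sum_i\min_{\xi\in\C}\operatorname{rank}(A_i-\xi)\quad(A_i\in\cC_i).
\]
By \cite[Theorem 1.1]{ST}, it suffices to treat the range $g\ge1$ or $\ell\ge2n$.

\begin{thm}\label{t:tame}
Let $\cC$ be tame, with $g\ge1$ or $\ell\ge2n$. Then $\cX(g,\overline\cC)$ admits a symplectic resolution if and only if one of the following holds:
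\begin{itemize}
\item $\cC$ is $q$-indivisible;
\item $p(\cC)=1$;
\item $\cC=2\cdot\cC'$, where $\prod_i\det\cC_i'=1$ and $p(\cC')=2$.
\end{itemize}
\end{thm}

This decides all three families left open after \cite[Corollary 1.12]{ST}.

\subsection{Multiplicative quiver varieties and fission varieties}\label{ss:main}
A \emph{fission surface} $S$ is a collection of surfaces with boundary, glued by Stokes structures (Definition \ref{d:fission}). It has a lattice $L$ of dimension vectors with a symmetric form, and moduli spaces $\mm_{q,\theta}(S,\alpha)$. In Section \ref{s:roots} we construct, by an explicit algorithm, a quiver $Q$ and a primitive isometric embedding of $L$ in the root lattice $\Z^{Q_0}$. Every quiver $Q$ arises in this way from a surface with $L=\Z^{Q_0}$ and $\mm_{q,\theta}(S,\alpha)=\mm_{q,\theta}(Q,\alpha)$.

Put $p(\alpha)=1-\frac12(\alpha,\alpha)$. Let $R^+_{q,\theta}$ be the set of positive roots $\alpha\in L$ with $q^\alpha=1$ and $\theta\cdot\alpha=0$. Let $\Sigma_{q,\theta}$ consist of those $\alpha\in R^+_{q,\theta}$ such that $p(\alpha)>\sum p(\beta_j)$ whenever $\alpha$ is a sum of two or more $\beta_j\in R^+_{q,\theta}$. A vector with $q^\alpha=1$ is \emph{$q$-indivisible} if it is not of the form $m\beta$ with $m\ge2$ and $q^\beta=1$.

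We can extend $\theta$ to $\Z^{Q_0}$, and extend $q$ so that $q^\gamma=1$ forces $\gamma\in L$. The sets above are then those of \cite{ST}, whose combinatorial results therefore apply. In particular, each $\alpha\in\N R^+_{q,\theta}$ has a \emph{canonical decomposition}
\[
\alpha=n_1\sigma_1+\dots+n_l\sigma_l,\qquad \sigma_i\in\Sigma_{q,\theta}\text{ distinct},
\]
which every decomposition into elements of $\Sigma_{q,\theta}$ refines (\cite{CB02}, \cite[Theorem 6.17(i)]{ST}). Our main result is the following.

\begin{thm}\label{t:main}
Let $S$ be any fission surface and let $\alpha\in\N R^+_{q,\theta}$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\mm_{q,\theta}(S,\alpha)$ admits a projective symplectic resolution.
\item[(b)] It admits a proper symplectic resolution.
\item[(c)] Each of its points has an \'etale neighbourhood admitting a proper symplectic resolution.
\item[(d)] Each $\sigma_i$ is $q$-indivisible, or equals $2\beta$ with $q^\beta=1$ and $p(\beta)=2$.
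\end{enumerate}
\end{thm}

The hypothesis on $\alpha$ only says that the variety is non-empty. This is part of the structure theorem on which the proof rests.

\begin{thm}\label{t:structure}
A $\theta$-stable object of dimension $\alpha$ exists if and only if $\alpha\in\Sigma_{q,\theta}$. The variety $\mm_{q,\theta}(S,\alpha)$ is non-empty if and only if $\alpha\in\N R^+_{q,\theta}$. It is then an irreducible symplectic singularity, and direct sum gives an isomorphism
\[
\prod_i\Sym^{n_i}\mm_{q,\theta}(S,\sigma_i)\xrightarrow{\ \sim\ }\mm_{q,\theta}(S,\alpha).
\]
\end{thm}

For quivers, the last assertion is \cite[Conjecture 7.1]{ST}.

\subsection{Outline of the paper}
Section \ref{s:fission} contains the definitions. In Section \ref{s:compact} we compactify the moduli spaces by modules over a finite-dimensional algebra. A single identity on this compactification shows that non-emptiness persists as $q$ varies, and that the stable locus is connected. Section \ref{s:local} gives the local structure, and Section \ref{s:roots} the root system. Theorem \ref{t:structure} is proved in Section \ref{s:decomp}. The other theorems are proved in Section \ref{s:res}. There the factoriality argument of \cite{KLS,BS,ST} is replaced by the ramification of a Brauer class, which obstructs every proper resolution. We end with some questions.

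\section{Fission varieties}\label{s:fission}

\subsection{Stokes structures}
We recall standard material; see \cite{Mal,Bo14,BY}. Let $s=k/r>0$ be in lowest terms, and let $\Xi\subset\C$ be a finite set stable under the $r$-th roots of unity. The branches of the functions $cz^{-s}$, $c\in\Xi$, form a covering $\widetilde C\to C$ of the circle of directions at $z=0$. Its components have degree $r$, except that $c=0$ gives a component of degree one, the \emph{core}.

The \emph{Stokes diagram} consists of the graphs in $C\times\mathbb R$ of the real parts of these branches on $|z|=1$. We call them \emph{strands}, and perturb them slightly so that they have only double points, in distinct directions. The universal cover of $C$ is covered by arcs of length $\pi/s$ over which any two strands cross exactly once. We call these \emph{half-periods}.

A \emph{Stokes structure} on a local system $V$ on $C$ gives a flag in each direction without a crossing. Its steps are indexed by the strands from bottom to top, and it is locally constant. At a crossing, only the subspace between the two strands changes, and its old and new values are complementary in the corresponding two-step subquotient. The graded pieces then glue to a local system $\gr V$ on $\widetilde C$. We use the following consequence of the Bruhat decomposition.
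\begin{enumerate}
\item[(H)] The flags at the ends of a half-period are opposite, so they define a grading of $V$ by the strands. All intermediate flags are those given by this grading. Conversely, any pair of opposite flags arises in this way.
\end{enumerate}

\subsection{Fission surfaces}
\begin{defn}\label{d:fission}
A \emph{fission surface} is a compact oriented surface $S$, with components $S_i$ ($i\in I$), and the following structure on its boundary. Some boundary circles $C$ are \emph{poles}, each with its own \emph{slope} $s$ and set $\Xi$. The others are \emph{formal circles}. Their union is identified with the disjoint union of the coverings $\widetilde C$, reversing orientations.

Let $q\in(\C^\times)^I$, and let $\epsilon_i=\prod(-1)^{\deg-1}$, the product being over the formal circles of $S_i$. An object of the category $\cA_q$ consists of:
\begin{itemize}
\item a local system $V$ on $S$ minus one interior point of each $S_i$, with scalar clockwise monodromy $\epsilon_iq_i$ around that point;
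\item a Stokes structure at each pole;
\item an isomorphism of $\gr V$ with the restriction of $V$ to the formal circles.
\end{itemize}
\end{defn}

The ranks of $V$ form its dimension vector. This lies in the sublattice $L\subset\Z^I$ on which the rank at each pole is the sum of the ranks of the strands. Set
\begin{equation}\label{e:form}
(\alpha,\beta)=\sum_i\chi(S_i)\alpha_i\beta_i-\sum_{\text{crossings}}\alpha_{\mathrm{down}}\,\beta_{\mathrm{up}},
\end{equation}
where the subscripts denote the components carrying the descending and the ascending strand. The form is symmetric, because two closed curves of a diagram cross equally often in the two senses.

One may multiply the monodromy at a pole by a scalar $t$, and its formal monodromies by $t^{\deg}$. Hence $\cA_q$ depends only on the character $\alpha\mapsto q^\alpha$ of $L$. We use this freely to normalise $q$.

\subsection{Moduli spaces}
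In terms of Stokes matrices, an object is a representation of a quiver $\Gamma$ with vertex set $I$. This quiver has two loops for each handle and one for each formal circle. At each pole it has one arrow for each strand, giving the components of a map $\gr V\to V$, and one arrow for each crossing, giving the entries of the Stokes matrices. The handle loops, the formal loops and the maps $\gr V\to V$ must be invertible. This defines an affine open subset $\Rep^\circ(\Gamma,\alpha)$.

The remaining condition is $\Phi=q$, where $\Phi\colon\Rep^\circ(\Gamma,\alpha)\to\GL(\alpha)$ collects the relations of the surfaces $S_i$, multiplied by the signs $\epsilon_i$. This description holds in families over any $\C$-algebra. The signs are chosen so that
\begin{equation}\label{e:det}
\textstyle\prod_i\det\Phi_i=1 .
\end{equation}
Thus $q^{\vdim V}=1$ for every object. Counting arrows shows that the Euler form of $\Gamma$ satisfies
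\begin{equation}\label{e:euler}
\langle\alpha,\beta\rangle_\Gamma+\textstyle\sum_i\alpha_i\beta_i=(\alpha,\beta)\qquad(\alpha,\beta\in L).
\end{equation}

The category $\cA_q$ is abelian of finite length. For $\theta\in\Z^I$, an object $V$ is \emph{$\theta$-semistable} if $\theta\cdot\vdim V=0$ and $\theta\cdot\vdim V'\le0$ for all subobjects $V'$. It is \emph{$\theta$-stable} if it is non-zero and the inequality is strict for $0\ne V'\ne V$. As in \cite{King}, the GIT quotient
\[
\mm_{q,\theta}(S,\alpha)=\Phi^{-1}(q)/\!\!/_{\!\theta}\GL(\alpha)
\]
parametrises polystable objects. We usually omit $S$, and write $\mm^s_{q,\theta}(\alpha)$ for the stable locus.

The space $\Rep^\circ(\Gamma,\alpha)$ is a fusion product of doubles and of the quasi-Hamiltonian fission spaces of \cite{Bo14,BY}. In the ramified case we use the slice on which all but one of the $r$ cyclically permuted blocks of a formal monodromy are the identity. The quasi-Hamiltonian axioms restrict to this slice, since the whole space is induced from it. So $\mm^s_{q,\theta}(\alpha)$ is a smooth symplectic variety, of pure dimension $2p(\alpha)$ if non-empty.

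\subsection{Examples}
\begin{eg}\label{eg:quiver}
A \emph{node} is a disc bounded by a pole with $s=2$ and $\Xi=\{\pm1\}$. We normalise $q$ to be $1$ on it. An object on a node is a pair of maps $a\colon V\to W$ and $b\colon W\to V$ with $1+ab$ invertible. The formal monodromies are $(1+ba)^{-1}$ and $1+ab$; see \cite[\S4]{Bo14}. A node joining $S_i$ to $S_j$ contributes $(\alpha_i-\alpha_j)(\beta_i-\beta_j)$ to \eqref{e:form}.

Given a quiver $Q$, take a sphere with holes for each vertex and a node for each arrow. Then $L=\Z^{Q_0}$ with its Cartan form, and $\cA_q$ is the category of finite-dimensional modules over the multiplicative preprojective algebra.
\end{eg}

\begin{eg}\label{eg:wild}
A general irregular class is treated one level at a time; see \cite{Mal} and \cite[Proposition 7.12]{Bo14}. After removing a common exponential factor, the leading terms of the exponents define a pole. The remaining terms define irregular classes with fewer exponents on the components of $\widetilde C$. We attach annuli to these components and repeat.

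Finally, we confine each formal monodromy to the closure of its class by attaching a type A leg, chosen from its minimal polynomial; see \cite[\S8]{CBS} and \cite[Lemma 9.3]{Bo15}. This identifies $\cX(g,\overline\cC)$ with some $\mm_{q,0}(S,\alpha)$. Boalch's varieties of coloured quivers \cite{Bo15} are obtained as in Example \ref{eg:quiver}, with each node replaced by a disc carrying an irregular class of levels $2$ and $1$.
\end{eg}

\section{A compactification}\label{s:compact}

\subsection{The algebra $B_q$}
Attach to each pole a collar containing its Stokes diagram, with the top edge of the collar on $S$. Add two vertical lines in general position, which cut the collar into two halves. The strands and these lines divide each other into \emph{segments}, and divide the collar into \emph{regions}. We define a quiver $\Delta$ in three steps.

First, take a vertex for each region and an arrow $\iota$ across each segment. It points upwards across a strand, and from the first half to the second across a vertical line. Around an intersection point we label the four regions $0,1,2,3$, so that the arrows $\iota_{ji}\colon i\to j$ form a clockwise path $0\to1\to3$ and an anticlockwise path $0\to2\to3$.

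Second, for each $\iota$ add a new vertex, and an arrow $\pi$ to it from the head of $\iota$. At each intersection point add an arrow $g_1$ from the head of $\pi_{10}$ to that of $\pi_{32}$, and an arrow $g_2$ from the head of $\pi_{20}$ to that of $\pi_{31}$. The arrows $g_j$ along the strands form unoriented cycles, which we identify with the formal circles. The two top regions of a collar, with the two arrows between them, are identified with the pole.

Third, extend these boundary cycles to a triangulation of $S$ in which no other edge joins two boundary vertices. Orient the new edges acyclically and away from the boundary. The resulting quiver $\Delta$ has no oriented cycles.

Let $B_q$ be the quotient of $\C\Delta$ by the following relations. For each segment, $\pi\iota=0$. For each intersection point, the three elements
\[
\rho_0=\iota_{31}\iota_{10}-\iota_{32}\iota_{20},\qquad
\rho_1=\pi_{32}\iota_{31}-g_1\pi_{10},\qquad
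\rho_2=g_2\pi_{20}-\pi_{31}\iota_{32}
\]
vanish. For each triangle, the clockwise path from source to sink minus the anticlockwise one vanishes. In one marked triangle of each $S_i$, the anticlockwise path is first multiplied by $\epsilon_iq_i$.

A vector $\alpha\in L$ determines a vector $\hat\alpha$ for $\Delta$, depending linearly on $\alpha$. Its value on the vertices of $S_i$ is $\alpha_i$. Its value on a region is the sum of the ranks of the strands below. It is zero on the new vertices belonging to vertical segments.

Call a $B_q$-module of dimension $\hat\alpha$ \emph{regular} if every arrow has maximal rank. Then the maps $\iota$ define flags, the maps $\pi$ are their graded quotients, and invertibility of the $g_j$ is the complementarity at crossings. So regular modules are the same as objects of $\cA_q$, also in families. They are closed under extensions.

\begin{lem}\label{l:stab}
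Given $\theta$ and $\alpha$, there is a stability parameter $\Theta$ for $\Delta$ such that an object of $\cA_q$ of dimension at most $\alpha$ is $\theta$-(semi)stable if and only if it is a $\Theta$-(semi)stable $B_q$-module.
\end{lem}

\begin{proof}
We construct linear forms $\ell_1,\dots,\ell_4$ vanishing on all $\hat\gamma$, $\gamma\in L$, with the following property. On a submodule $N'$ of a regular module $N$, the first non-zero $\ell_j$ is negative, and if all vanish then $N'$ is regular. It then suffices to extend $\theta$ to $\Delta$ and add $m^4\ell_1+m^3\ell_2+m^2\ell_3+m\ell_4$ with $m\gg0$.

Let $\ell_1$ be the sum of $\dim N'_{t(a)}-\dim N'_{h(a)}$ over the edges of $S$ and the arrows across vertical lines. If it vanishes, $N'$ gives a local subsystem $V'$ on $S$.

Fix finitely many half-periods covering each pole. For one of them, with $n$ strands, let $F_j$ and $F'_j$ be the flags at its ends, and let $V=\bigoplus U_j$ be the grading of (H). Let $\ell_2$ be the sum, over the half-periods and over $j$, of
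\[
\dim N'_{F_j}+\dim N'_{F'_{n-j}}-\dim V'.
\]
Each term is at most $0$. If all vanish, then $V'=\bigoplus(V'\cap U_j)$ and $N'_{F_j}=V'\cap F_j$. In that case $\pi$ embeds $V'\cap U_j$ in the space of $N'$ on the $j$-th strand, whose dimension we call $d_j$.

Let $\ell_3$ be the sum of $\dim V'-\sum_jd_j$ over the half-periods. It is now at most $0$, and it vanishes only if $\dim(V'\cap U_j)=d_j$ throughout.

Let $\ell_4$ be the sum over all regions $R$ of $\dim N'_R-\sum_{j\text{ below }R}d_j$. By (H), $N_R$ is a sum of some of the $U_j$. So each term is at most $0$, with equality only if $N'_R=V'\cap N_R$. If all terms vanish, $N'$ is regular.
\end{proof}

\subsection{Duality}
Let $M$ and $N$ be families of $B_q$-modules, free over a commutative $\C$-algebra $R$. We allow $q\in(R^\times)^I$. There is a standard complex
\begin{equation}\label{e:complex}
\bigoplus_c\Hom(N_c,M_c)\xrightarrow{d_0}\bigoplus_a\Hom(N_{t(a)},M_{h(a)})\xrightarrow{d_1}\bigoplus_\rho\Hom(N_{t(\rho)},M_{h(\rho)}),
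\end{equation}
indexed by the vertices, arrows and relations, in which $d_1$ linearises the relations.

Let $P$ be an $R$-module. Through the trace pairing, a linear map from the last term to $P$ is a collection $\phi$ of maps $\phi_\rho\colon M_{h(\rho)}\to N_{t(\rho)}\otimes P$. Its composite with $d_1$ is the collection of cyclic derivatives $\partial_a\phi\colon M_{h(a)}\to N_{t(a)}\otimes P$ of $\sum\phi_\rho\rho$. In all formulas, arrows to the left of $\phi_\rho$ act on $N$, and those to the right act on $M$.

Each triangle and each intersection point gives maps $z_c\colon M_c\to N_c\otimes P$ at its vertices. For a triangle whose path of length two is $ba$, with any scalar absorbed in $a$, they are $\phi_\rho ba$, $a\phi_\rho b$ and $ba\phi_\rho$. For an intersection point, writing $\phi_j=\phi_{\rho_j}$, they are
\begin{align*}
z_0&=\phi_0\iota_{31}\iota_{10},&
z_1&=(\iota_{10}\phi_0+\phi_1\pi_{32})\iota_{31},\\
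z_3&=\iota_{31}\iota_{10}\phi_0+\iota_{31}\phi_1\pi_{32}+\iota_{32}\phi_2\pi_{31},&
z_2&=(\iota_{20}\phi_0+\phi_2\pi_{31})\iota_{32},
\end{align*}
together with $\pi_{j0}\phi_jg_j$ at the tail of $g_j$ and $g_j\pi_{j0}\phi_j$ at its head. These formulas are modelled on the central element of a dimer algebra.

\begin{lem}\label{l:z}
Suppose that $a\,\partial_a\phi=0$ and $(\partial_a\phi)\,a=0$ for every arrow $a$. Then $z_c$ depends only on $c$, and $z(\phi)=(z_c)$ is a homomorphism $M\to N\otimes P$.
\end{lem}

\begin{proof}
By the relations, the maps attached to one triangle or intersection point commute with all of its arrows. For example, $z_3\iota_{31}=\iota_{31}z_1$ because $\pi_{31}\iota_{31}=0$.

Ignore the bottom regions and the new vertices of vertical segments, which carry zero spaces in all our modules. Each remaining arrow belongs to two triangles or intersection points, and occurs in them with opposite signs. For the $g_j$, this is the orientation condition in Definition \ref{d:fission}.

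The two values of $z$ at the tail of $a$ differ by $\pm(\partial_a\phi)a$. The two values at its head differ by $\pm a\,\partial_a\phi$, except that at the head of an arrow $\iota$ they differ by
\[
\pm\bigl(\iota\,\partial_\iota\phi-(\partial_\pi\phi)\,\pi\bigr).
\]
Indeed, the relation $\pi\iota$ contributes two cancelling terms to this expression. An intersection point contributes $z_1,z_3,-z_2,-z_3$ for $\iota=\iota_{10},\iota_{31},\iota_{20},\iota_{32}$ respectively. All these differences vanish by hypothesis. Going around a vertex proves the claim.
\end{proof}

Now let $N$ be an object of $\cA_q$. At each intersection point choose complements of $\iota_{10}N_0\subset N_1$ and $\iota_{20}N_0\subset N_2$. Define $C^\bullet(N,M)$ from \eqref{e:complex} by restricting the components $\rho_1$ and $\rho_2$ to these complements. A \emph{brick} is an object whose endomorphism algebra is $\C$.

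\begin{prop}\label{p:dual}
\begin{enumerate}
\item[(i)] The first two cohomology groups of $C^\bullet(N,M)$ are $\Hom(N,M)$ and $\Ext^1(N,M)$.
\item[(ii)] If $N$ is a brick, then $z$ gives an isomorphism $\Hom_R(H^2,P)\cong\Hom(M,N\otimes P)$.
\item[(iii)] If $M$ has dimension $\hat\beta$, the Euler characteristic is $(\vdim N,\beta)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The identity
\[
\rho_1\iota_{10}=\pi_{32}\rho_0+(\pi_{32}\iota_{32})\iota_{20}-g_1(\pi_{10}\iota_{10})
\]
and its mirror image show that the restriction does not change $\ker d_1$.

(ii) A functional on $H^2$ is a collection $\phi$ with all $\partial_a\phi=0$, in which $\phi_1$ and $\phi_2$ take values in the complements. Suppose that $z(\phi)=0$. At the sink of a triangle this gives $\phi_\rho=0$. At the head of $g_j$ it gives $\phi_j=0$, and then $z_3=0$ gives $\phi_0=0$. Finally $\partial_\pi\phi=\iota\phi_{\pi\iota}$, so $\phi=0$. Hence $z$ is injective.

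If $H^2$ vanished for $M=N$, then $N$ would deform along every first-order deformation of $q$, contrary to \eqref{e:det}. Since $N$ is a brick, some $\phi$ therefore has $z(\phi)=\mathrm{id}_N$. For any $f\colon M\to N\otimes P$ we then have $z(\phi f)=f$.

(iii) Put $\alpha=\vdim N$. The vertices, edges and triangles of $S$ contribute $\sum\chi(S_i)\alpha_i\beta_i$. Assign every other region, and every segment of a strand, to the crossing or vertical line at its left end.

At a crossing, let $x_j$ and $y_j$ be the dimensions of $N$ and $M$ in region $j$. A segment $i\to j$ contributes $-x_jy_j+x_jy_i-x_iy_i$. Region $2$, the segments $0\to2$ and $2\to3$, and the relations $\rho_0,\rho_1,\rho_2$ add up to
\[
-(x_2-x_0)(y_1-y_0)=-\alpha_{\mathrm{down}}\beta_{\mathrm{up}}.
\]
Along a vertical line, the regions cancel against the arrows across the line. The segments of strands cancel against the relations at the intersection points.
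\end{proof}

\begin{coro}\label{c:ext}
For a brick $N$ and any $M$ in $\cA_q$,
\begin{equation}\label{e:ext}
\dim\Ext^1(N,M)=\dim\Hom(N,M)+\dim\Hom(M,N)-(\vdim N,\vdim M).
\end{equation}
In particular $p(\vdim N)\ge0$. The map $\Phi$, with target the subgroup $\prod\det=1$, is smooth at $N$.
\end{coro}

\begin{proof}
The formula is Proposition \ref{p:dual}. Together with \eqref{e:euler}, it shows that the image of $d\Phi$ at $N$ has codimension one in $\mathfrak{gl}(\alpha)$.
\end{proof}

\subsection{Varying $q$}
Suppose that $q^\alpha=1$, and let $\beta=\alpha/\gcd(\alpha_i)$. The set
\[
T(q,\alpha)=\{q'\in(\C^\times)^I\mid (q')^\beta=q^\beta\}
\]
is a coset of a subtorus. For very general $q'$ in it, $(q')^\gamma=1$ forces $\gamma$ to be proportional to $\alpha$.

\begin{prop}\label{p:deform}
Suppose that $\cA_q$ contains a brick of dimension $\alpha$. Then $\mm_{q',\theta}(\alpha)\ne\emptyset$ for every $q'\in T(q,\alpha)$ and every $\theta$ with $\theta\cdot\alpha=0$.
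\end{prop}

\begin{proof}
Write $T=T(q,\alpha)$. By Corollary \ref{c:ext}, an object of dimension $\alpha$ exists over a very general point of $T$. Its composition factors have dimensions proportional to $\alpha$. Treating each of them separately, we may assume that the object is simple. By the same corollary, simple objects then exist over a dense subset of $T$.

Take $\Theta$ from Lemma \ref{l:stab}. Perturb it to a parameter $\Theta'$ which is generic subject to $\Theta'\cdot\hat\alpha=0$. Simple objects remain stable, and regular $\Theta'$-semistable modules are $\theta$-semistable. Let $\mathcal R\to T$ be the relative scheme of modules of dimension $\hat\alpha$. Its GIT quotient is projective over $T$, since $\Delta$ has no oriented cycles. So there is an arc $x\in\mathcal R(\C[[t]])$ with regular generic point, whose closed point $x_0$ is semistable and lies over $q'$. We will move this arc into the fibre over $q'$.

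Let $\xi\in\Z^I$ satisfy $\xi\cdot\alpha=0$. Choose a vertex $c_i$ of the marked triangle of each $S_i$, and regard $\xi$ as a weight supported on these vertices. The module $x_0$ is semistable for both $\Theta'$ and $m\Theta'+\xi$ when $m\gg0$. A ratio of semi-invariants therefore gives a unit on an affine neighbourhood $\Spec R$ of $x_0$, whose weight is a non-zero multiple of $\xi$. Let $M$ be the tautological module over $R$. Differentiating the semi-invariance of this unit shows that $z\mapsto\sum\xi_i\tr z_{c_i}$ factors through $d_0$. Hence
\begin{equation}\label{e:trace}
\textstyle\sum_i\xi_i\tr z_{c_i}=0\quad\text{for every homomorphism }z\colon M\to M\otimes P.
\end{equation}

Consider \eqref{e:complex} with $N=M$. Let $w$, in its last term, be the derivative of the relations along $\sum\xi_iq_i\,\partial/\partial q_i$. Let $P$ be the quotient of the last term by all elements $d_1v$ with
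\begin{equation}\label{e:log}
v_a=y_aa+ay'_a,\qquad y_a\in\End(M_{h(a)}),\quad y_a'\in\End(M_{t(a)}).
\end{equation}
The projection $\phi$ onto $P$ satisfies the hypothesis of Lemma \ref{l:z}. By \eqref{e:trace},
\[
\phi(w)=-\textstyle\sum_i\xi_i\tr z(\phi)_{c_i}=0.
\]
So $d_1v=-w$ for some $v$ of the form \eqref{e:log}. Equivalently, $Dq_i=\xi_iq_i$ and $Da=v_a$ define a derivation $D$ of $R$. By \eqref{e:log}, it preserves the ideal $J_a$ of maximal minors of each arrow.

For $\varepsilon\in t\C[[t]]$, the formula
\[
x'=\sum_{n\ge0}\frac{\varepsilon^n}{n!}\,x\circ D^n
\]
defines another homomorphism $R\to\C[[t]]$ with closed point $x_0$. We have $x'(q_i)=e^{\varepsilon\xi_i}x(q_i)$. For $f\in J_a$, the difference $x'(f)-x(f)$ lies in $t\,x(J_a)\C[[t]]$. So the generic point of $x'$ is still regular.

Repeating this for a basis of vectors $\xi$, we make the parameter constant and equal to $q'$. Thus the regular semistable locus over $q'$ has a $\C((t))$-point, and so is non-empty.
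\end{proof}

If $\alpha$ is $q$-indivisible and $\theta$ is generic, semistable objects are stable. This gives the following.

\begin{coro}\label{c:deform}
For $q$-indivisible $\alpha$, the existence of a brick of dimension $\alpha$ in $\cA_{q'}$ does not depend on $q'\in T(q,\alpha)$.
\end{coro}

\subsection{Connectedness of the stable locus}
The next proof is Mukai's Chern class argument, in the form of \cite[Theorem 4.1]{KLS} and \cite{Mar}. McGerty and Nevins \cite{MN} used that method, with a different compactification, to study the cohomology of multiplicative quiver varieties.

\begin{prop}\label{p:conn}
If $\mm^s_{q,\theta}(\alpha)$ is non-empty, it is irreducible. If in addition $p(\alpha)=1$, then $\mm^s_{q,\theta}(m\alpha)=\emptyset$ for $m\ge2$.
\end{prop}

\begin{proof}
Put $d=2p(\alpha)$. If $d=0$, any two stable objects are isomorphic by \eqref{e:ext}, so let $d\ge2$. Choose $\Theta$ as in Lemma \ref{l:stab}, for the bound $m\alpha$. Then $\mm^s_{q,\theta}(\alpha)$ is open in the projective moduli space of $\Theta$-semistable $B_q$-modules. Let $Y$ be a connected component of it.

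There is a smooth projective variety $Z$ of dimension $d$, with a family $\mathcal E$ of semistable $B_q$-modules, which maps onto $\overline Y$. To see this, add to $\Delta$ a vertex of dimension $1$, with $\hat\alpha_c$ arrows to each vertex $c$. For a generic stability parameter near $\Theta$ which is positive on the new vertex, the moduli space is projective and fine \cite[\S5]{King}. It can be chosen to map onto the original one, since each $M_c$ can be framed by a basis. Take a subvariety generically finite over $\overline Y$, and resolve it.

For $N\in\cA_q$ of dimension $\gamma$, the complex $C^\bullet(N,\mathcal E)$ consists of vector bundles on $Z$. The class $K_\gamma=[C^1]-[C^0]-[C^2]$ depends only on $\gamma$, is linear in $\gamma$, and has rank $-(\gamma,\alpha)$. If $N$ is stable of dimension $\alpha$ and $N\notin Y$, there are no homomorphisms in either direction between $N$ and the fibres of $\mathcal E$. By Proposition \ref{p:dual}, $K_\alpha$ is then the class of a bundle of rank $d-2$. Hence $c_d(K_\alpha)=0$.

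Now let $N$ be a general point of $Y$. It has $\nu\ge1$ preimages in $Z$, at which $Z\to\overline Y$ is \'etale. The groups $H^0$ and $H^2$ vanish at all other points. Near a preimage, the complex is the sum of a split exact complex and a complex $\OO\to\OO^d\to\OO$. By Proposition \ref{p:dual}, the zero scheme of either map is the subscheme on which $\mathcal E$ is the constant family $N$. This is the reduced point.

Blow up the $\nu$ points, with total exceptional divisor $D$. Replace $C^0$ by its saturation in $C^1$, and $C^2$ by the image of $d_1$. The middle cohomology is now a bundle of rank $d-2$ and class
\[
K_\alpha+2[\OO]-[\OO(D)]-[\OO(-D)].
\]
Its total Chern class is $c(K_\alpha)/(1-D^2)$. Hence $0=c_d(K_\alpha)+D^d$, that is, $c_d(K_\alpha)=\nu\ne0$. So no stable object lies outside $Y$.

Finally, suppose that $d=2$ and that $N$ is stable of dimension $m\alpha$. Then $C^\bullet(N,\mathcal E)$ is exact at both ends in every fibre, and has Euler characteristic $0$. So $mK_\alpha=0$, which contradicts $c_2(K_\alpha)\ne0$.
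\end{proof}

\section{Singularities of fission varieties}\label{s:local}
Let $N_1,\dots,N_l$ be pairwise non-isomorphic $\theta$-stable objects. Let $Q'$ be a quiver with Cartan matrix $(\vdim N_j,\vdim N_k)$, and let $\Pi$ be its undeformed additive preprojective algebra. For $e\in\N^l$, put $x=\bigoplus N_j^{e_j}$ and $\alpha=\vdim x$.

For multiplicative quiver varieties, the following local description is due to Kaplan and Schedler \cite{KS}, after \cite{BGV}; see also \cite{Dav}. We give a direct proof along the same lines.

\begin{thm}\label{t:local}
The completion at $x$ of a Luna slice in $\Phi^{-1}(q)$ is $\GL(e)$-equivariantly isomorphic to the completion of $\Rep(\Pi,e)$ at $0$.
\end{thm}

\begin{proof}
Let $\Gamma'$ be the Ext-quiver of the $N_j$ as representations of $\Gamma$. Choose cocycles $c_\gamma$ representing its arrows. For a representation $W$ of $\Gamma'$, put $F(W)=\bigoplus N_j\otimes W_j$, with an arrow $a$ acting by $a\otimes1+\sum c_\gamma(a)\otimes W_\gamma$. The image of $\Rep(\Gamma',e)$ is a linear slice at $x$. Since $\C\Gamma$ is hereditary, $F$ is an equivalence from nilpotent representations of $\Gamma'$ to representations filtered by the $N_j$.

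The series $\log(q^{-1}\Phi(F(W)))$ is the value at $W$ of a matrix $\Psi$ over the completed path algebra of $\Gamma'$. This matrix does not depend on $e$. Its linear part consists of maps
\[
\Ext^1_\Gamma(N_j,N_k)\longrightarrow\textstyle\bigoplus_{i\in I}\Hom\bigl((N_j)_i,(N_k)_i\bigr)
\]
with kernels $\Ext^1_{\cA_q}(N_j,N_k)$. By \eqref{e:euler} and \eqref{e:ext}, they are surjective for $j\ne k$. For $j=k$ the image has codimension one, and by \eqref{e:det} it consists of the elements of total trace zero.

So all components of $\Psi$ other than these traces can be included in a system of free generators, and eliminated. What remains is the completed path algebra of the Ext-quiver in $\cA_q$. It has one relation $\rho_j$ at each vertex, with no linear term. By \eqref{e:det}, $\rho=\sum\rho_j$ has trace zero in every dimension. Distinct cyclic words have linearly independent traces, so each homogeneous part of $\rho$ has the form $\sum_a[a,u_a]$. In particular, the quadratic part is $\sum\omega_{ab}ab$ with $\omega$ skew-symmetric.

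Suppose that $\omega$ is degenerate. A vector in its radical gives a non-split extension $0\to N_k\to E\to N_j\to0$. Compute $\Hom(N_k,E)$ and $\Ext^1(N_k,E)$ by the standard three-term complex for the relations $\rho_1,\dots,\rho_l$. Its Euler characteristic is $(\vdim N_k,\vdim E)$. Its second differential vanishes, and its last term has dimension $1+\delta_{jk}$. Then \eqref{e:ext} gives $\dim\Hom(E,N_k)=1+\delta_{jk}$. But this dimension is $\delta_{jk}$, a contradiction.

So $\omega$ is non-degenerate. After a linear change of generators, the quadratic part of $\rho$ is the preprojective relation of $Q'$. A term $\sum[a,u_a]$ of degree at least three is removed by the substitution $a^*\mapsto a^*\mp u_a$, which otherwise affects only higher degrees. These substitutions converge, and identify our algebra with the completion of $\Pi$.
\end{proof}

\begin{coro}\label{c:local}
\begin{enumerate}
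\item[(i)] The completion of $\mm_{q,\theta}(\alpha)$ at $x$ is that of $\Rep(\Pi,e)/\!\!/\GL(e)$ at $0$, and the stable and simple loci correspond. In particular, $\mm_{q,\theta}(\alpha)$ is normal, with rational Gorenstein singularities.
\item[(ii)] The point $x$ lies in the closure of the set of bricks if and only if $\Pi$ has a brick of dimension $e$.
\end{enumerate}
\end{coro}

\begin{proof}
Use Luna's slice theorem, \cite{CB03} and \cite[Theorem 1.2]{BS}. For (ii), note that the set of bricks in $\Rep(\Pi,e)$ is open and stable under scaling.
\end{proof}

\section{The root system of a fission surface}\label{s:roots}
Given a primitive isometric embedding $L\subset\Z^{Q_0}$, consider the following properties, required for all $q$.
\begin{enumerate}
\item[(R1)] The dimension vector of a brick in $\cA_q$ is a positive root.
\item[(R2)] Every $q$-indivisible positive root in $L$ is the dimension vector of a brick in $\cA_q$.
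\end{enumerate}

\begin{thm}\label{t:roots}
Every fission surface has an embedding $L\subset\Z^{Q_0}$ satisfying \textup{(R1)} and \textup{(R2)}.
\end{thm}

We will use the following fact twice. If $p(\alpha)\ge0$ and a positive rational multiple of $\alpha$ is a root, then $\alpha$ is a root.

\subsection{Surfaces of quiver type}
Say that $S$ is of \emph{quiver type} if the following hold.
\begin{enumerate}
\item[(Q1)] The monoid $L\cap\N^I$ is generated by a basis $(e_v)$ of $L$, in which \eqref{e:form} is the Cartan form of a quiver $Q$.
\item[(Q2)] An object with disconnected support in $Q$ is decomposable.
\item[(Q3)] If $ne_v$ is a root and $q^{ne_v}=1$, there is an object of dimension $ne_v$.
\end{enumerate}

\begin{lem}\label{l:reflect}
Let $S$ be of quiver type, and let $v$ be a loop-free vertex with $q^{e_v}=1$. If $\alpha\ne e_v$ is the dimension vector of a brick in $\cA_q$, then so is $s_v\alpha=\alpha-(\alpha,e_v)e_v$.
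\end{lem}

\begin{proof}
Apply Corollary \ref{c:local}(ii) with $\theta=0$ to the composition factors of the brick, together with the simple object of dimension $e_v$. This reduces us to a brick $W$ over $\Pi$.

The simple module at $v$ cannot be both a submodule and a quotient of $W$. If it is not a quotient, the sum of the arrows into $W_v$ is surjective, and we replace $W_v$ by its kernel. If it is not a submodule, we use the cokernel of the outgoing arrows. These are the reflection functors of \cite{BK}. They preserve endomorphism algebras on such modules, and act by $s_v$ on dimension vectors.
\end{proof}

\begin{prop}\label{p:quivertype}
A surface of quiver type satisfies \textup{(R1)} and \textup{(R2)}.
\end{prop}

\begin{proof}
We use induction on the sum of the coordinates of $\alpha$, for all $q$ at once. If $\alpha$ is not proportional to $e_v$, then $T(q,\alpha)$ contains a point $q'$ with $(q')^{e_v}=1$.

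(R1) By (Q2), the support of $\alpha$ is connected. If $(\alpha,e_v)\le0$ for all $v$, then $\alpha$ lies in the fundamental region and is a root. Otherwise $(\alpha,e_v)>0$ for a loop-free vertex $v$. If $\alpha$ is proportional to $e_v$, then $p(\alpha)\ge0$ gives $\alpha=e_v$.

In the remaining case take $q'$ as above, and a generic $\theta$. Proposition \ref{p:deform} gives a stable object of $\cA_{q'}$ of dimension $c\alpha$, with $0<c\le1$. By Lemma \ref{l:reflect} and induction, $cs_v\alpha$ is a root. Hence $\alpha$ is a root.

(R2) If $\alpha$ is supported at one vertex, use (Q3); the object is simple by $q$-indivisibility. Assume otherwise. By Corollary \ref{c:deform}, we may replace $q$ by any point of $T(q,\alpha)$. If $(\alpha,e_v)>0$ for some $v$, we arrange that $q^{e_v}=1$, and apply induction and Lemma \ref{l:reflect}.

Now let $\alpha$ lie in the fundamental region. We first arrange that $\alpha$ is a sum of smaller roots $\gamma$ with $q^\gamma=1$. If a vertex $v$ of the support has a loop, take $q^{e_w}=1$ for all $w\ne v$, and use $\alpha_ve_v$ and the $e_w$. If there is no such vertex, then $\alpha-e_v$ is a root for some $v$ \cite[Proposition 5.1]{Kac}, and we take $q^{e_v}=1$. Each of these smaller roots is a multiple of a $q$-indivisible root. By induction there is an object of dimension $\alpha$, and hence a semisimple one, $\bigoplus N_j^{e_j}$.

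The vector $e=(e_j)$ is indivisible, since $\alpha$ is $q$-indivisible. It pairs non-positively with each vertex of $Q'$. If its support were disconnected, a proper non-zero summand would have dimension $\alpha'=\sum t_v\alpha_ve_v$ with $(\alpha',\alpha-\alpha')=0$. Now
\[
(\alpha',\alpha-\alpha')=\sum_vt_v(1-t_v)\alpha_v(\alpha,e_v)+\sum_{v<w}(e_v,e_w)\alpha_v\alpha_w(t_v-t_w)^2,
\]
and all terms on the right are at most $0$. So $\alpha'$ would be proportional to $\alpha$, contradicting $q$-indivisibility.

Hence $e$ is an indivisible root of $Q'$. By \cite[Theorem 1.3]{BS}, $\Pi$ has a module of dimension $e$ which is stable for a generic parameter. Corollary \ref{c:local}(ii) gives the required brick.
\end{proof}

\subsection{Reduced surfaces}
Call a component \emph{plain} if all its boundary circles are formal circles of nodes. Call $S$ \emph{reduced} if each component is a node, or plain, or an annulus of the following kind. One end is a pole or a formal circle which does not belong to a node. The other end is joined by a node to a plain component.

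\begin{lem}\label{l:reduced}
A reduced surface all of whose slopes are at least $1$ is of quiver type.
\end{lem}

\begin{proof}
(Q1) The ranks of the components without poles are free coordinates on $L$. These components are the vertices of $Q$. By \eqref{e:form}, handles give loops, and nodes between vertices give edges.

Consider a pole of slope $s$ whose annulus is joined to the plain component $u$. Let $v$ and $w$ be distinct annuli carrying its formal circles, of degrees $r_v$ and $r_w$. The pole contributes $r_v$ edges between $v$ and $u$, and $r_vr_w(s-1)$ edges between $v$ and $w$. It also contributes $\frac12(r_v-1)(r_vs-r_v-1)$ loops at $v$. These are non-negative integers; compare the diagrams of \cite{Dou}.

(Q2) Consider the vertices which meet at such a pole and lie in the support. They are connected in $Q$, unless $u$ has rank zero and $s=1$. In that case the monodromy at the pole is scalar, and two half-periods make up the circle. By (H), a single grading splits all the flags. So the object splits according to the components of its support.

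(Q3) If $v$ has no loop, then $n=1$. For a plain component, or an annulus with $r_v=1$, the trivial rank one object will do. If $v$ is plain and has a loop, then a handle, or a node with $a$ invertible, contributes an arbitrary commutator. Every $n$-th root of unity is the commutator of a diagonal matrix and a cyclic permutation matrix, so the object exists.

There remains an annulus with $r_v=r>1$, at a pole of slope $k/r>1$. We need a Stokes structure on a trivial local system, with $r$ strands of rank $n$. Its formal monodromy must be $(-1)^{r-1}$ times a given $n$-th root of unity.

Two consecutive half-periods leave $l=(k-r)(r-1)$ further crossings. So we must choose flags $F^{(0)},\dots,F^{(l)}$ related by these crossings, and a flag $F'$ opposite to $F^{(0)}$ and $F^{(l)}$. We keep every $F^{(j)}$ opposite to $F'$, which identifies $\gr F^{(j)}$ with $\gr F'$.

Suppose that the $j$-th crossing involves the pieces $U$ and $U'$ of the grading defined by $F^{(j-1)}$ and $F'$. Define $F^{(j)}$ by replacing $U$ with the graph of an arbitrary isomorphism $w_j\colon U\to U'$. The transports along the two strands are then $-w_j$ and $w_j^{-1}$. So the formal monodromy is $(-1)^l$ times the boundary holonomy of an arbitrary rank $n$ local system on a surface with $r$ discs and $l$ bands. (These are the charts of \cite{STWZ}, with matrix coefficients.)

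This surface is oriented and has one boundary circle. Its genus is $(l-r+1)/2=p(e_v)$, and $l\equiv r-1\pmod2$. So the holonomy is an arbitrary product of $p(e_v)$ commutators, as required.
\end{proof}

In particular, the surfaces of Example \ref{eg:quiver} are of quiver type, with the given quiver. Those of tame character varieties are of quiver type with the crab-shaped quivers of \cite{ST}.

\subsection{Two moves}
For the first move, cut $S$ along a curve parallel to a boundary circle and insert a node. Call the result $S'$. Then $L\subset L'$ is the sublattice on which the ranks on the two sides agree, and the inclusion is isometric. For any extension $q'$ of $q$, the objects on $S$ are the objects on $S'$ in which the map $a$ of the new node is invertible.

\begin{lem}\label{l:node}
If $S'$ satisfies \textup{(R1)} and \textup{(R2)}, so does $S$.
\end{lem}

\begin{proof}
(R1) is clear. For (R2) we adapt Wiedemann's device of inserting a vertex \cite{Wie}. Let $\alpha\in L$ be a $q$-indivisible root. By Corollary \ref{c:deform}, we may move $q'$ to a very general point of $T(q',\alpha)$. The objects of dimension $\alpha$ on $S'$ are then simple, and they form a non-empty variety of dimension $2p(\alpha)$. It suffices to show that $a$ is generically invertible.

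Suppose that $a\colon V\to W$ has corank $c>0$. Factor it as $a_2a_1$ through its image $U$. The pairs $(a_1,ba_2)$ and $(a_2,a_1b)$ define an object $\widehat M$ on the surface with two nodes in series. Here the intermediate annulus carries $U$ and has parameter $1$.

By the choice of $q'$, all composition factors of $\widehat M$ but one are supported on this annulus and its nodes. No such factor is a subobject or a quotient, since $a_2$ is injective and $a_1$ is surjective. So $\widehat M$ is simple.

We have $p(\vdim\widehat M)=p(\alpha)-c^2$, and $\widehat M$ determines $b$ up to $\Hom(W/U,\ker a)$. The locus of corank $c$ therefore has dimension at most $2(p(\alpha)-c^2)+c^2<2p(\alpha)$.
\end{proof}

The second move is a Fourier transform. Let $k<r$ and $0\in\Xi$. Consider holonomic $\mathcal D$-modules on the affine line with no finite singularity other than $0$. The Fourier transform is an equivalence between the following two classes.
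\begin{enumerate}
\item[(A)] Modules which are regular at $0$, and whose exponents at $\infty$ are of the form $cz^{-k/r}$ with $c\in\Xi$.
\item[(B)] Modules which are regular at $\infty$, and whose exponents at $0$ are of the form $cz^{-k/(r-k)}$ with $c\in\Xi'$.
\end{enumerate}
Here $z$ is the local coordinate, $0\in\Xi'$, and the non-zero orbits of $\Xi$ and $\Xi'$ correspond bijectively. The monodromy on the vanishing cycles of (A) at $0$ becomes the monodromy of (B) at $\infty$. The formal monodromy of the core of (A) becomes the monodromy on the vanishing cycles of the regular part of (B) at $0$. The other formal monodromies are multiplied by $(-1)^k$.

This is the stationary phase theorem; see \cite{Mal} and \cite[Theorem 5.1]{Sab}. Also by \cite{Mal}, a germ of holonomic module is equivalent to a Stokes structure together with a node joining its core to the vanishing cycles.

Now let $S$ be reduced, with a pole of slope $k/r<1$. We may assume that $0\in\Xi$, by adding a core together with further components of rank zero. An object on the annulus of this pole and its node is a module of class (A). Remove the annulus and the node. Make the freed circle of the plain component a pole of class (B). Attach its formal circles as before, except for the core. Join the new core, through a new annulus and a node, to the old core circle. Call the result $S'$.

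Normalise $q$ to be $1$ on the removed and the new components. The factor $(-1)^k$ is exactly the change in the signs $\epsilon_i$. Identify $L$ with $L'$ by the ranks on the surviving components. Let $w$ be the rank of the plain component and $c$ that of the old core. Let $m_j$ be the ranks of the other formal circles, and put $m=\sum m_j$. The new core has rank $c'=w-(r-k)m$. The identification is an isometry, because
\[
(rm+c-w)^2-k\Bigl(rm^2+2mc-\sum m_j^2\Bigr)=(c-c')^2-k\Bigl((r-k)m^2+2mc'-\sum m_j^2\Bigr).
\]

\begin{lem}\label{l:fourier}
If $S'$ satisfies \textup{(R1)} and \textup{(R2)}, so does $S$.
\end{lem}

\begin{proof}
Gluing along a circle only requires conjugate monodromies. So an object with given $q$ and $\alpha$ exists on $S$ if and only if one exists on $S'$.

Suppose that $S$ has a brick of dimension $\alpha$. Then both surfaces have objects over a very general point of $T(q,\alpha)$. A simple factor on $S'$ shows that a rational multiple of $\alpha$ is a root. This gives (R1).

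If $\alpha$ is a $q$-indivisible root, then $S$ has an object of dimension $\alpha$ over a very general point of $T(q,\alpha)$. This object is simple, and Corollary \ref{c:deform} gives (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:roots}]
Apply the first move beside every pole and formal circle which does not belong to a node. This makes the surface reduced. While some slope is less than $1$, apply the second move, and then the first move beside the new pole. The surface stays reduced and the denominator of that slope decreases, so the process stops. The final surface satisfies (R1) and (R2) by Lemma \ref{l:reduced} and Proposition \ref{p:quivertype}. Lemmas \ref{l:node} and \ref{l:fourier} carry these properties back to $S$.
\end{proof}

\section{General dimension vectors and decomposition}\label{s:decomp}
Fix an embedding as in Theorem \ref{t:roots}. By (R2) and Proposition \ref{p:deform}, $\mm_{q,\theta}(\alpha)$ is non-empty for each $\alpha\in R^+_{q,\theta}$. With (R1), this shows that it is non-empty exactly for $\alpha\in\N R^+_{q,\theta}$.

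\subsection{Dimension vectors of stable objects}
\begin{prop}\label{p:dense}
If $\alpha\in\Sigma_{q,\theta}$, the stable locus is dense in $\mm_{q,\theta}(\alpha)$.
\end{prop}

\begin{proof}
Let $(Q',e)$ be the local model at a point. Suppose that $e\notin\Sigma_0(Q')$. By repeated use of \cite[Theorem 5.6]{CB01}, $e$ is a sum of two or more elements $e^{(j)}\in\Sigma_0(Q')$ with $\sum p(e^{(j)})\ge p(e)$. These are dimension vectors of simple $\Pi$-modules \cite[Theorem 1.2]{CB01}. By Corollary \ref{c:local}(ii) and (R1), their images in $L$ lie in $R^+_{q,\theta}$. This contradicts $\alpha\in\Sigma_{q,\theta}$.

So $e\in\Sigma_0(Q')$. Simple modules are then dense in $\Rep(\Pi,e)$, again by \cite[Theorem 1.2]{CB01}.
\end{proof}

\begin{prop}\label{p:star}
The dimension vector $\alpha$ of a $\theta$-stable object $N$ lies in $\Sigma_{q,\theta}$.
\end{prop}

\begin{proof}
By (R1), $\alpha\in R^+_{q,\theta}$. Suppose that $\alpha\notin\Sigma_{q,\theta}$. We use the classification of such roots in \cite[Theorem 8.1]{CB01} and \cite[Theorem 6.16]{ST}. It is stated up to admissible reflections, which preserve the form and the sets $R^+_{q,\theta}$ and $\Sigma_{q,\theta}$. One of the following holds.
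\begin{enumerate}
\item $(\alpha,\rho)>0$ for some real root $\rho\in\Sigma_{q,\theta}$.
\item $\alpha=m\lambda$ with $m\ge2$, $\lambda\in\Sigma_{q,\theta}$ and $p(\lambda)=1$.
\item After admissible reflections, $\alpha=\kappa+m\lambda$ lies in the fundamental region, with $\lambda\in R^+_{q,\theta}$, and either $m=1$ or $p(\lambda)=1$. The supports of $\kappa$ and $\lambda$ are disjoint and joined by one edge, at whose ends these vectors take the value $1$.
\end{enumerate}
In case (1), Proposition \ref{p:dense} gives a stable object of dimension $\rho\ne\alpha$. By \eqref{e:ext}, it has a non-zero map to or from $N$, which is impossible. Case (2) is excluded by Proposition \ref{p:conn}.

In case (3), $\kappa$ is also a root. Indeed, it can pair positively only with the vertex on the joining edge. If it does, then either $\kappa$ is that simple root, or the vertex has a single neighbour in the support of $\kappa$, with value $1$. Reflecting then deletes the vertex, and we repeat. So $\kappa\in R^+_{q,\theta}$, $(\kappa,\lambda)=-1$ and $p(\alpha)=p(\kappa)+mp(\lambda)$.

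Perturb $\theta$ to a parameter $\theta_1$, generic subject to vanishing on $\kappa$ and $\lambda$. Both vectors are indivisible and their supports are disjoint, so neither decomposes in $R^+_{q,\theta_1}$. Thus both lie in $\Sigma_{q,\theta_1}$. We now undo the reflections.

Choose pairwise non-isomorphic $\theta_1$-stable objects $N_0$ of dimension $\kappa$ and $N_1,\dots,N_m$ of dimension $\lambda$. By \eqref{e:ext} there is an extension
\[
0\to N_0\to E\to N_1\oplus\dots\oplus N_m\to0
\]
all of whose components are non-zero. Every non-zero subobject of $E$ on which $\theta_1$ vanishes contains $N_0$. So $E$ is stable for a small perturbation $\theta_2$ of $\theta_1$ with $\theta_2\cdot\alpha=0$ and $\theta_2\cdot\lambda>0$.

The objects $E$ depend on $2p(\kappa)+2mp(\lambda)=2p(\alpha)$ parameters. By Proposition \ref{p:conn}, they are dense in $\mm^s_{q,\theta_2}(\alpha)$. None of them is $\theta$-stable. But the $\theta$-stable objects form an open subset containing $N$, a contradiction.
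\end{proof}

\subsection{Proof of Theorem \ref{t:structure}}
The first two assertions are now proved. Let $\sigma\in\Sigma_{q,\theta}$. By Propositions \ref{p:conn} and \ref{p:dense}, $\mm_{q,\theta}(\sigma)$ is irreducible of dimension $2p(\sigma)$. By the definition of $\Sigma_{q,\theta}$, its non-stable locus has codimension at least two. So the symplectic form extends to a symplectic form on the smooth locus. The singularities are rational and Gorenstein, and hence symplectic by \cite[Theorem 6]{Nam1}.

Now let $\alpha\in\N R^+_{q,\theta}$. By Proposition \ref{p:star}, the summands of a polystable object give a refinement of the canonical decomposition. So the direct sum map is surjective. It has finite fibres. It is generically injective, because a sum of $\sum n_i$ stable objects can be grouped into $\sum n_i$ non-zero summands in only one way. The target is normal, so the map is an isomorphism by Zariski's main theorem. Finally, products and symmetric powers of symplectic singularities are symplectic singularities. \qed

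\section{Symplectic resolutions}\label{s:res}
A resolution of a symplectic singularity is symplectic if and only if it is crepant. By \cite[Lemma 4.8]{ST}, a $q$-divisible element of $\Sigma_{q,\theta}$ has $p\ge2$. By the same lemma, $n_i=1$ in the canonical decomposition whenever $p(\sigma_i)\ge2$.

For $\sigma\in\Sigma_{q,\theta}$, let $\theta'$ be a generic small perturbation of $\theta$ with $\theta'\cdot\sigma=0$, rescaled to be integral. The projective morphism
\begin{equation}\label{e:vgit}
\mm_{q,\theta'}(\sigma)\longrightarrow\mm_{q,\theta}(\sigma)
\end{equation}
is a symplectic isomorphism over the stable locus. By Theorem \ref{t:structure}, it is birational and crepant.

\subsection{The Brauer obstruction}
The following argument uses unramified Brauer classes as birational invariants, in the manner of Artin and Mumford \cite{AM}.

\begin{prop}\label{p:brauer}
Let $\sigma=n\beta\in\Sigma_{q,\theta}$, where $\beta$ is $q$-indivisible, $n\ge2$ and $(n,p(\beta))\ne(2,2)$. Let $U$ be a non-empty smooth symplectic variety. Then $\mm_{q,\theta}(\sigma)\times U$ has a point no \'etale neighbourhood of which admits a proper crepant resolution.
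\end{prop}

\begin{proof}
Put $X=\mm_{q,\theta'}(\sigma)\times U$ and $X^s=\mm^s_{q,\theta'}(\sigma)\times U$. The multiples $a\beta$ with $1\le a\le n$ lie in $\Sigma_{q,\theta'}$. The non-stable locus is covered by direct sums of objects of dimensions $a\beta$ and $b\beta$, with $a+b=n$. These have codimension
\[
4ab\,(p(\beta)-1)-2\ge6.
\]
So $X$ has terminal singularities \cite{Nam2}.

The bundle of algebras $\End(\bigoplus_i\C^{\alpha_i})$, with $\alpha=\sigma$, descends from the stable representations to an Azumaya algebra on $X^s$. Let $\eta$ be its Brauer class.

By Theorem \ref{t:structure}, there is a $\theta'$-stable object $N$ of dimension $\beta$. Let $x=(N^{\oplus n},u)\in X$. The local quiver at $N^{\oplus n}$ has one vertex and $p(\beta)\ge2$ loops. Let $\zeta$ be a primitive $n$-th root of unity. Choose $A,B\in\GL_n$ with $A^n=B^n=1$ and $AB=\zeta BA$. Let the first two loops act by $t_1A$ and $t_2B$, and let all other arrows of the doubled quiver act by zero. This is a family of $\Pi$-modules over $\C[[t_1,t_2]]$ whose generic member is absolutely simple.

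Scaling $t_1$ or $t_2$ by $\zeta$ has the effect of conjugation by $B^{-1}$ or $A$ respectively. By Theorem \ref{t:local}, we get a morphism
\[
f\colon\Spec\C[[t_1^n,t_2^n]]\longrightarrow X.
\]
It sends the closed point to $x$, and the generic point $\Spec K$ into $X^s$. By equivariance, the pull-back of $\eta$ to $K$ is the class of the algebra generated by $t_1A$ and $t_2B$. This is the cyclic algebra $(t_1^n,t_2^n)_\zeta$.

Let $R$ be the local ring of $\C[[t_1^n,t_2^n]]$ at the prime $(t_2^n)$. The residue of this class at $R$ is $t_1^{\pm n}$, which is not an $n$-th power in $\C((t_1^n))$. Therefore
\begin{equation}\label{e:ramified}
f^*\eta\in\operatorname{Br}(K)\ \text{ does not lie in }\operatorname{Br}(R).
\end{equation}

Suppose that $Y\to X_0$ is a proper crepant resolution of a connected \'etale neighbourhood of the image of $x$. Replace $X$ by its base change to $X_0$; the morphism $f$ lifts to it. Every prime divisor of $Y$ has discrepancy zero over $X_0$, and hence over $X$. Since $X$ is terminal and proper over $X_0$, it is a divisor on $X$, and so it meets $X^s$. Thus $\eta$ is unramified at all codimension one points of $Y$. By purity \cite[\S6]{Gro}, it extends to a class $\eta_Y$ on the smooth variety $Y$.

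By Hironaka's theorem, there is a sequence of blow-ups with smooth centres $W\to X^s$ such that the rational map to $Y$ becomes a morphism. The pull-backs of $\eta$ and $\eta_Y$ to $W$ agree generically. Since $W$ is smooth, they agree. The $K$-point of $X^s$ given by $f$ lifts to $W$, since the fibres of each blow-up are projective spaces. Its image in $Y$ extends to an $R$-point, because $Y$ is proper over $X_0$. Pulling back $\eta_Y$ to $R$ contradicts \eqref{e:ramified}.
\end{proof}

\begin{rem}
The proof needs a stable object of dimension $\beta$ only for $\theta'$, and not for $\theta$. This is why it reaches case (c) after \cite[Corollary 1.12]{ST}. It applies equally to Nakajima quiver varieties, where it weakens the hypothesis of $\Sigma$-divisibility in \cite[Theorem 1.7]{BS} to divisibility.
\end{rem}

\subsection{Proof of Theorem \ref{t:main}}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. If (d) fails for $\sigma_1$, then $n_1=1$. Apply Proposition \ref{p:brauer}, with $U$ the smooth locus of the product of the other factors in Theorem \ref{t:structure}. This shows that (c) fails.

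Assume (d). It suffices to resolve each factor. If $\sigma_i$ is $q$-indivisible, then all $\theta'$-semistable objects are stable, and \eqref{e:vgit} is a projective symplectic resolution. If moreover $n_i>1$, its source is a point or a smooth symplectic surface. In the latter case, the Hilbert scheme of $n_i$ points resolves the symmetric power.

Let $\sigma_i=2\beta$ with $q^\beta=1$ and $p(\beta)=2$. The non-stable points of $\mm_{q,\theta'}(2\beta)$ have the form $N\oplus N'$, with $N$ and $N'$ stable of dimension $\beta$. If $N\not\cong N'$, Corollary \ref{c:local} gives a transverse $A_1$ singularity. If $N\cong N'$, it gives the quiver variety of the two-loop quiver in dimension two. In both cases, blowing up the reduced singular locus is a crepant resolution; see \cite{LS} and \cite[Theorem 1.6]{BS}. This can be checked on completed local rings. So the same blow-up of $\mm_{q,\theta'}(2\beta)$, composed with \eqref{e:vgit}, is a projective symplectic resolution. \qed

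\subsection{Proof of Theorems \ref{t:wild} and \ref{t:tame}}
Write $\cX(g,\overline\cC)=\mm_{q,0}(S,\alpha)$ as in Example \ref{eg:wild}. The determinant condition reads $q^\alpha=1$. Multiples of formal data correspond to multiples of dimension vectors, so the two notions of $q$-divisibility agree. The first assertion of Theorem \ref{t:wild} is part of Theorem \ref{t:structure}.

An irreducible connection with formal data $\cC$ gives an object whose leg maps are injective inwards and surjective outwards. This object is simple, so $\alpha\in\Sigma_{q,0}$. If $\alpha=m\beta$ with $m\ge2$, the dimension of the variety is $2+2m^2(p(\beta)-1)$. This equals $10$ exactly when $m=p(\beta)=2$. Theorem \ref{t:wild} now follows from Theorem \ref{t:main}.

In Theorem \ref{t:tame}, $\alpha$ lies in the fundamental region of a crab-shaped quiver, and $p(\alpha)=p(\cC)$. If $p(\alpha)=1$, the support is affine Dynkin. All canonical summands then have $p\le1$, so (d) holds. If $\alpha\in\Sigma_{q,0}$, the claim is Theorem \ref{t:main}.

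By \cite[Theorem 6.16]{ST} and the proof of \cite[Corollary 6.28]{ST}, the only other possibility is a framed affine Dynkin quiver with $\alpha=(1,m\delta)$. This vector is indivisible. Each of its canonical summands has a coordinate equal to $1$, or has $p\le1$. So (d) holds in this case too. \qed

\section{Open questions and future directions}
Our arguments use the abelian category $\cA_q$ throughout, and do not apply to fission varieties for other reductive groups. Proposition \ref{p:brauer}, however, only needs a terminal crepant model and a ramified Brauer class. It would be interesting to know for which other symplectic singularities such a class explains the absence of a resolution.

Theorem \ref{t:main} decides whether a resolution exists, but does not list the resolutions. We have also worked with reduced varieties only, and have not examined the scheme structure of $\Phi^{-1}(q)/\!\!/\GL(\alpha)$.

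\end{document}
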